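\documentclass[12pt,a4paper]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title[Limit cycles of random polynomial vector fields]{Limit cycles of random polynomial vector fields: a rotation principle and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{34C07, 60G60, 30B20}

\begin{document}

\begin{abstract}
We count the limit cycles of a planar vector field whose components are random polynomials of degree $d$. This is the average-case form of the second part of Hilbert's sixteenth problem. For the Kostlan ensemble, we show that the number of limit cycles in the whole plane, divided by $d$, converges in $L^1$ to a finite positive constant. For centered Gaussian coefficients of polynomial growth, including the Kac ensemble, the expected number is at most a power of $\log d$. For non-centered coefficients with regular densities it is at most a power of $d$. The proofs rest on a deterministic inequality: on average over the rotations of a vector field, its limit cycles are no longer than its isoclines. This bounds limit cycles in terms of real roots of polynomials in one variable.
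\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

The real roots of a polynomial $p$ are the rest points of the equation $\dot x=p(x)$. The theory of real roots of random polynomials, begun by Littlewood and Offord \cite{lo} and Kac \cite{kac}, therefore describes the long-time behavior of a random polynomial flow on the line. That theory is now very detailed. Coefficients of polynomial growth were treated by Do, Nguyen and Vu \cite{dnv}. Do \cite{do} allowed nonzero means, using a comparison principle between the deterministic and the random part of the polynomial. Fluctuations in the non-centered case were recently studied by Do, Nguyen and O'Rourke \cite{dno}.

This paper concerns the next dimension. We consider the flow $\dot x=X(x)$ on $\R^2$, where $X=(P,Q)$ and
$$P(x)=\sum_{j+k\le d}p_{jk}x_1^jx_2^k,\qquad Q(x)=\sum_{j+k\le d}q_{jk}x_1^jx_2^k$$
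have random coefficients. The rest points can still be counted by the Kac--Rice formula. But a planar flow also has limit cycles, and these are not defined by algebraic equations. Bounding their number $N(X)$ in terms of $d$ is the second part of Hilbert's sixteenth problem; see the survey \cite{ily}. Smale's thirteenth problem \cite{smale} asks for a bound that is polynomial in $d$. There are examples with at least $cd^2\log d$ limit cycles \cite{cl}.

The random version of the problem has mostly been studied near a linear center, where limit cycles correspond to zeros of an analytic function of one variable. Brudnyi \cite{bru} bounded the average number of small limit cycles of a small random perturbation of the center. Lundberg \cite{lund} and Krishnapur, Lundberg and Nguyen \cite{kln} obtained limit laws and asymptotics in such perturbative models, in which the cycles are governed by real zeros of random power series and of polynomials with coefficients of power growth. Away from the perturbative regime, the closest result to ours is Lundberg's lower bound $\E N(X)\ge cd$ for the Kostlan ensemble \cite{lund}, which left the upper bound open. We do not know of an earlier polynomial upper bound for $\E N(X)$ in any of the ensembles considered below.

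We determine the asymptotics of $N(X)$ for the Kostlan ensemble. We also prove upper bounds for two classes of coefficients that are familiar from the one-dimensional theory: coefficients of polynomial growth, and non-centered coefficients. The second class is described by the following condition.

\begin{condition}\label{cond}
The coefficients $p_{jk},q_{jk}$ are independent. For some $B\ge1$, each of them has second moment at most $1$ and an absolutely continuous density $f$ with $\int (f')^2/f\le B^2$.
\end{condition}

The densities may differ from one coefficient to another, and the means need not be related to each other or to the variances. The bound on the second moments is a normalization, since multiplying $X$ by a constant does not change its orbits.

\subsection{Notational conventions}
We write $A\lesssim A'$ or $A=O(A')$ if $|A|\le CA'$ for a constant $C$. Constants are absolute unless a subscript or the context says otherwise. We always assume $d\ge2$.

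Vector fields are $C^\infty$ on $\R^2$. An \emph{equilibrium} is a zero of the field, and a \emph{cycle} is a non-constant periodic orbit. A cycle is a \emph{limit cycle} if it is isolated among cycles. It is \emph{hyperbolic} if the derivative of its return map is not $1$; hyperbolic cycles are limit cycles, and they persist under small perturbations. We write $\ell(\gamma)$ for the length of $\gamma$. A cycle \emph{surrounds} the points in the bounded component of its complement. By index theory, every cycle surrounds an equilibrium.

Let $\varphi=\arg X$. The gradient $\nabla\varphi$ is well defined where $X\neq0$, and $v\cdot\nabla\varphi=X\wedge(DX\,v)/|X|^2$, where $u\wedge v=u_1v_2-u_2v_1$. Hence
\begin{equation}\label{e.angle}
|v\cdot\nabla\varphi|\le \frac{|DX\,v-tX|}{|X|}\qquad\text{for all }v\in\R^2,\ t\in\R .
\end{equation}
Multiplying $X$ by a positive function changes neither its cycles nor $\varphi$.

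\subsection{Statement of results}
Identify $\R^2$ with $\C$ and let $X_\theta=e^{i\theta}X$. Thus every vector of the field is turned through the angle $\theta$, while its base point stays fixed. The fields $X_\theta$ have the same equilibria and the same $\nabla\varphi$, and $X_{\theta+\pi}=-X_\theta$.

Let $\cC(X)$ be the set of curves that are hyperbolic cycles of $X_\theta$ for some $\theta\in[0,\pi)$. A \emph{family} is a subset $\cA\subset\cC(X)$ whose union $[\cA]\subset\R^2$ is a Borel set. Let $\cA_\theta$ consist of the members of $\cA$ that are cycles of $X_\theta$. The \emph{mass} of $\cA$ is
$$\|\cA\|=\int_0^\pi\#\cA_\theta\,d\theta .$$

\begin{theorem}[Rotation principle]\label{t.rot}
Let $X$ be a smooth vector field. For almost every $\theta$, all cycles of $X_\theta$ are hyperbolic. Moreover, the following hold for every family $\cA$.

(1) For every $C^1$ function $g\ge0$,
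$$\int_0^\pi\sum_{\gamma\in\cA_\theta}\int_\gamma g\,ds\,d\theta\ \le\ \int_{[\cA]}\big(g|\nabla\varphi|+|\nabla g|\big)\,dx .$$

(2) Assume that all members of $\cA$ surround a point $z$. Let $r(\gamma)$ be the largest distance from $z$ to a point of $\gamma$, or else let it be the smallest such distance, with the same choice for all $\gamma$. Assume that every $\gamma\in\cA$ satisfies $r(\gamma)\in[r_1,r_2]$ and
$$\max_{x\in\gamma}|(x-z)\cdot\nabla\varphi(x)|\le\delta(r(\gamma))$$
for a Borel function $\delta\ge0$. Then $\displaystyle\|\cA\|\le\int_{r_1}^{r_2}\delta(r)\,\frac{dr}r$.
\end{theorem}

By the coarea formula, $\int|\nabla\varphi|\,dx$ is the integral over $\theta$ of the lengths of the isoclines $\{\varphi\equiv\theta \bmod\pi\}$. So part (1) with $g=1$ compares limit cycles with isoclines. If $X$ is polynomial, the isoclines are algebraic curves. For a line $L$, the variation of $\varphi$ along $L$ is
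\begin{equation}\label{e.roots}
V(L):=\int_L|\partial_L\varphi|=\int_0^\pi\#\{x\in L:\ X(x)\ne0,\ P(x)\cos\theta=Q(x)\sin\theta\}\,d\theta\le\pi d .
\end{equation}
In this way limit cycles are controlled by real roots of polynomials in one variable.

If $X$ is random and $X_\theta$ has the law of $X$ for all $\theta$, then almost surely all cycles of $X$ are hyperbolic, and
\begin{equation}\label{e.inv}
\E N(X)=\tfrac1\pi\,\E\|\cC(X)\| .
\end{equation}
This applies whenever $P$ and $Q$ are independent copies of a centered Gaussian polynomial.

Our main application is to the Kostlan ensemble, in which $p_{jk}$ and $q_{jk}$ are independent centered Gaussians of variance $\frac{d!}{j!\,k!\,(d-j-k)!}$.

\begin{theorem}\label{t.kostlan}
There is a constant $0<\kappa<\infty$ such that, for the Kostlan ensemble,
$$\lim_{d\to\infty}\E\Big|\frac{N(X)}d-\kappa\Big|=0 .$$
In particular $\E N(X)=(\kappa+o(1))d$.
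\end{theorem}

A formula for $\kappa$ in terms of stationary Gaussian fields is given in \eqref{e.kappa}.

The next result covers the Kac ensemble, in which all coefficients are standard Gaussian. More generally it covers standard deviations $(1+j+k)^\rho$ for any real $\rho$.

\begin{theorem}\label{t.growth}
Let $A>0$. Assume that the coefficients are independent centered Gaussians, and that $p_{jk}$ and $q_{jk}$ have the same standard deviation $c_{jk}\in[d^{-A},d^A]$. Then
$$\E N(X)\lesssim_A(\log d)^7 .$$
\end{theorem}

Finally we drop both Gaussianity and rotation invariance.

\begin{theorem}\label{t.noncentered}
Under Condition~\ref{cond} we have $\E N(X)\lesssim Bd^4\log(Bd)$.
\end{theorem}

For example, take \emph{any} polynomial field of degree at most $d$ with coefficients in $[-1,1]$, and add to each coefficient an independent centered Gaussian of standard deviation $\sigma\le1$. The expected number of limit cycles of the result is $O(\sigma^{-1}d^4\log(d/\sigma))$. Thus Smale's question has a positive answer on average, also in the presence of an arbitrary bounded deterministic part.

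We make no claim that the exponents $7$ and $4$ are optimal. The method needs an average over $\theta$. It gives no bound for an individual field, and it does not apply to discrete coefficients.

Several ingredients are classical. Rotated vector fields were introduced by Duff \cite{duff}; see also Perko \cite{perko}. Lemma~\ref{l.duff} and the breaking of saddle connections in Lemma~\ref{l.saddle} belong to that theory. Part (2) of Theorem~\ref{t.rot} is a quantitative form of the idea of comparing a cycle with its dilates, which goes back to Massera \cite{massera}. The passage from local limits to a law of large numbers follows the scheme of Nazarov and Sodin \cite{ns} for nodal sets. The new ingredient is the use of the rotated family to obtain integral upper bounds.

\subsection{Outline of the paper}
In Section~\ref{s.app} we derive Theorems~\ref{t.growth} and~\ref{t.noncentered} from Theorem~\ref{t.rot}. Theorem~\ref{t.rot} is proved in Section~\ref{s.rot}, together with an $L^p$ version of part (1). Section~\ref{s.local} contains the upper bounds for the Kostlan ensemble, and Section~\ref{s.lln} completes the proof of Theorem~\ref{t.kostlan}.

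\section{Sample applications of the rotation principle}\label{s.app}

\subsection{A deterministic bound}
Call a number $K\ge2$ \emph{admissible} for $X$ if the following two properties hold.
\begin{itemize}
\item[(K1)] If $|x|\ge K$, then $X(x)\ne0$ and $|x\cdot\nabla\varphi(x)|\le K/|x|$.
\item[(K2)] If $X(z)=0$ and $0<|x-z|\le1/K$, then $X(x)\neq0$ and $|(x-z)\cdot\nabla\varphi(x)|\le K|x-z|$.
\end{itemize}
Any number larger than an admissible one is admissible. Let $K(X)$ be the least admissible integer, or $\infty$ if there is none. Note that $K(X_\theta)=K(X)$.

\begin{proposition}\label{p.det}
Let $X$ be a polynomial field of degree at most $d$ with $Z$ equilibria, and let $K$ be admissible. For $\Lambda\ge1$ put
$$\Delta=\int_{-9K}^{9K}\Big[\big(V(\{x_1=t\})-\Lambda\big)_++\big(V(\{x_2=t\})-\Lambda\big)_+\Big]dt .$$
Then
$$\|\cC(X)\|\lesssim(1+Z)(\Lambda\log K+K\Delta).$$
In particular, if $P$ and $Q$ have no common factor, then
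\begin{equation}\label{e.det}
\|\cC(X)\|\lesssim d^3\log K(X).
\end{equation}
\end{proposition}

\begin{proof}
If $S\subset[-9K,9K]^2$ is a square of side $s$ with sides parallel to the axes, then Fubini's theorem gives
\begin{equation}\label{e.square}
\int_S|\nabla\varphi|\,dx\le2s\Lambda+\Delta .
\end{equation}
Fix an equilibrium $z$, so that $|z|<K$. For a cycle surrounding $z$, let $r(\gamma)$ be its largest distance from $z$.

By (K2) and Theorem~\ref{t.rot}(2) with $\delta(r)=Kr$, the cycles with $r(\gamma)\le1/K$ have mass at most $1$.

Next let $\rho=2^j/K\le4K$ with $j\ge0$. A cycle with $\rho<r(\gamma)\le2\rho$ has length at least $\rho$ and lies in the square of side $4\rho$ centered at $z$. By Theorem~\ref{t.rot}(1) with $g=1$ and \eqref{e.square}, these cycles have mass at most $8\Lambda+\Delta/\rho$. Summing over $j$ and $z$ gives $O(Z(\Lambda\log K+K\Delta))$.

Every remaining cycle has a point with $|x|>3K$. If it also meets the disc $\{|x|\le K\}$, then it has length at least $K$ inside $\{|x|\le2K\}$. Choose $0\le g\le1$ equal to $1$ on the latter disc and supported in $\{|x|\le3K\}$, with $|\nabla g|\lesssim1/K$. Theorem~\ref{t.rot}(1) and \eqref{e.square} bound the mass of these cycles by $O(\Lambda+\Delta/K)$.

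A cycle that avoids $\{|x|\le K\}$ surrounds an equilibrium, hence the whole disc. Apply Theorem~\ref{t.rot}(2) with $z=0$, the smallest distance, and $\delta(r)=K/r$. These cycles have mass at most $1$.

For \eqref{e.det}, take $\Lambda=\pi d$. Then $\Delta=0$ by \eqref{e.roots}, and $Z\le d^2$ by B\'ezout's theorem.
\end{proof}

\subsection{The size of $K(X)$}
The following consequence of Taylor's theorem will be used twice.

\begin{lemma}\label{l.taylor}
Let $X(z)=0$, and let $s>0$ be the least singular value of $DX(z)$. Assume that $\|D^2X\|\le M$ on the disc $|x-z|\le r$, where $r\le s/M$. Then for $0<|x-z|\le r$ we have $X(x)\neq0$ and $|(x-z)\cdot\nabla\varphi(x)|\le M|x-z|/s$.
\end{lemma}

\begin{proof}
With $v=x-z$ we have $|X(x)|\ge s|v|/2$ and $|DX(x)v-X(x)|\le M|v|^2/2$. Now use \eqref{e.angle}.
\end{proof}

\begin{lemma}\label{l.cond}
Assume that the coefficients are independent, with second moments at most $1$ and densities bounded by $B\ge1$. There is an absolute constant $C$ such that
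$$\P\big(K(X)>CH^{25}\big)\lesssim1/H\qquad\text{for all }H\ge Bd^2 .$$
\end{lemma}

\begin{proof}
Outside an event of probability $O(1/H)$, all coefficients are at most $H$ in absolute value. Assume this, and put $|x|_*=\max(1,|x_1|,|x_2|)$. The first and second derivatives of $X$ are then $O(H^3|x|_*^d)$ within distance $1/d$ of $x$.

Let $X^{\rm top}$ be the homogeneous part of degree $d$, and let $S$ be the boundary of $[-1,1]^2$. On $S$, the map $X^{\rm top}$ has Lipschitz constant $O(H^2)$. At each point of $S$ one of the monomials $x_1^d,x_2^d$ equals $\pm1$, so the value of $X^{\rm top}$ there has density at most $B^2$. A union bound over a net of spacing $H^{-7}$ shows that $\min_S|X^{\rm top}|\ge H^{-5}$ outside an event of probability $O(H^7B^2H^{-10})=O(1/H)$. For $x=t\omega$ with $\omega\in S$ and $t\ge1$,
$$X(x)=t^dX^{\rm top}(\omega)+O(H^3t^{d-1}),\qquad DX(x)x-d\,X(x)=O(H^3t^{d-1}).$$
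By \eqref{e.angle}, (K1) holds with some $K=O(H^8)$.

We claim that the expected number of equilibria $z$ with $|z|\lesssim H^8$ and $|\det DX(z)|\le\epsilon|z|_*^{2d}$ is $O(B^2\epsilon H^{16})$. Consider the region where $|x|_*=|x_1|$. Write $X/x_1^d=c+Y$, where $c\in\R^2$ is the coefficient of $x_1^d$ and $Y$ is independent of $c$. The equilibria in question solve $Y(z)=-c$ and lie in the set $\{|\det DY|\le\epsilon\}$. Condition on $Y$. Since $c$ has density at most $B^2$, the area formula bounds their expected number by $B^2\epsilon$ times the area of the region considered. The regions $|x|_*=|x_2|$ and $|x|_*=1$ are treated in the same way, using the coefficient of $x_2^d$ and the constant term. This proves the claim.

Take $\epsilon=H^{-19}$. Outside a further event of probability $O(1/H)$, the least singular value of $DX(z)$ is $\gtrsim H^{-22}|z|_*^d$ at every equilibrium. By Lemma~\ref{l.taylor}, (K2) holds with some $K=O(H^{25})$.
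\end{proof}

\subsection{Non-centered coefficients}
We prove Theorem~\ref{t.noncentered}. Identify $X$ with its vector of coefficients. The map $X\mapsto X_\theta$ rotates each pair $(p_{jk},q_{jk})$, so it preserves Lebesgue measure. In particular, by Theorem~\ref{t.rot} and Fubini's theorem, almost every $X$ has only hyperbolic cycles.

Let $\mathbf f$ be the joint density. It has integrable first derivatives, so $\theta\mapsto\mathbf f(X_\theta)$ is absolutely continuous for almost every $X$. Its derivative is $(W\mathbf f)(X_\theta)$, where
$$W=\sum_{j+k\le d}\big(p_{jk}\,\tau(q_{jk})-q_{jk}\,\tau(p_{jk})\big)$$
and $\tau$ denotes the logarithmic derivative of the density of its argument. Each $\tau$ has mean zero and second moment at most $B^2$. The summands of $W$ are therefore independent and centered, and $\E W^2\lesssim B^2d^2$. Moreover,
$$\max_\theta\mathbf f(X_\theta)\le\int_0^{2\pi}\big((1+|W|)\mathbf f\big)(X_\theta)\,d\theta .$$
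Using \eqref{e.det} and the rotation invariance of $K(X)$, we obtain
\begin{align*}
\E N(X)&=\int\frac1{2\pi}\int_0^{2\pi}N(X_\theta)\,\mathbf f(X_\theta)\,d\theta\,dX\\
&\lesssim d^3\int\log K(X)\,\max_\theta\mathbf f(X_\theta)\,dX\ \lesssim\ d^3\,\E\big[(1+|W|)\log K(X)\big].
\end{align*}
Each one-dimensional density $f$ satisfies $\sup f\le\int|f'|\le B$. So Lemma~\ref{l.cond} applies, and it gives $\E(\log K(X))^2\lesssim\log^2(Bd)$. The Cauchy--Schwarz inequality completes the proof. \qed

\subsection{Coefficients of polynomial growth}
We prove Theorem~\ref{t.growth}. All constants in this subsection may depend on $A$. We need bounds for $V(L)$ and for the number $Z$ of equilibria. The first uses the argument of Littlewood and Offord \cite{lo}, based on Jensen's formula.

\begin{lemma}\label{l.lines}
For every $b>0$ there is $\Lambda=O_b(\log^2d)$ such that $\E(V(L)-\Lambda)_+\lesssim_b d^{-b}$ for every line $L$ parallel to an axis.
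\end{lemma}

\begin{proof}
By symmetry let $L=\{x_2=y\}$, and put $w=\max(1,|y|)$. The polynomial $h(t)=w^{-d}P(wt,y)$ has independent centered Gaussian coefficients, with variances in $[d^{-2A},(d+1)d^{2A}]$.

Cover $[-1,1]$ by $O(\log d)$ intervals $I$, with centers $t_I\in[-1,1]$, such that the complex discs $|t-t_I|\le|I|$ lie in $\{|t|\le1+2/d\}$. If $C$ is large in terms of $A$ and $b$, then with probability $1-O(d^{-b-1})$ we have $|h|\le d^C$ on these discs and $|h(t_I)|\ge d^{-C}$ for all $I$. By Jensen's formula, $h$ then has $O(\log d)$ roots in each $I$. The reciprocal polynomial $t^dh(1/t)$ is treated in the same way. Thus $P$ has $O_b(\log^2d)$ roots on $L$ with probability $1-O(d^{-b-1})$, and it almost surely has at most $d$. Since $P\cos\theta-Q\sin\theta$ has the law of $P$, the lemma follows from \eqref{e.roots}.
\end{proof}

\begin{lemma}\label{l.equil}
We have $\E Z\lesssim\log^4d$.
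\end{lemma}

\begin{proof}
It is enough to count equilibria in $[-1,1]^2$. Indeed, on the region $|x|_*=|x_1|$ we may divide by $x_1^d$ and use the variables $(1/x_1,x_2/x_1)$, which only permutes the $c_{jk}$. The same holds on the region $|x|_*=|x_2|$.

By the Kac--Rice formula \cite{ek}, the density of equilibria is $\frac1{2\pi}(\det\mathbf g)^{1/2}$, where $\mathbf g$ is the covariance matrix of the gradient of $P/(\E P^2)^{1/2}$. We have $\det\mathbf g\le\mathbf g_{11}\mathbf g_{22}$ and
$$\mathbf g_{11}\le\frac{\sum j^2c_{jk}^2x_1^{2j-2}x_2^{2k}}{\sum c_{jk}^2x_1^{2j}x_2^{2k}} .$$
The denominator is at least $d^{-2A}$, so $\mathbf g_{11}\le d^{O(1)}$. Let $J=C\log d/(1-|x_1|)$ with $C$ large. The terms with $j>J+1$ contribute at most $1$, and the others at most $(J+1)^2/x_1^2$. Hence
$$\mathbf g_{11}^{1/2}\lesssim\min\Big(d^{O(1)},\ \frac{\log d}{|x_1|(1-|x_1|)}\Big).$$
The right side has integral $O(\log^2d)$ over $x_1\in[-1,1]$. The analogous bound for $\mathbf g_{22}$ gives the lemma.
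\end{proof}

Apply Lemma~\ref{l.cond} to $d^{-A}X$ with $B=d^{2A}$. Together with \eqref{e.det}, it gives $K_0=d^{O(1)}$ such that
$$\E\big[\|\cC(X)\|\,1_{K(X)>K_0}\big]\lesssim1 .$$
On the event $K(X)\le K_0$, apply Proposition~\ref{p.det} with $K=K_0$ and with $\Lambda$ from Lemma~\ref{l.lines}. We have $\E\Delta\lesssim K_0d^{-b}$, and $Z\le d^2$ almost surely. For $b$ large this yields
$$\E\|\cC(X)\|\lesssim1+(1+\E Z)\Lambda\log K_0+d^{2-b}K_0^2\lesssim\log^7d .$$
Theorem~\ref{t.growth} follows from \eqref{e.inv}. \qed

\section{Rotated vector fields: background and main estimates}\label{s.rot}

In this section $X$ is an arbitrary smooth field. Let $U=U(X)$ be the union of all cycles, hyperbolic or not, of all the fields $X_\theta$.

If $x(t,\theta)$ is a smooth family of solutions of $\dot x=X_\theta(x)$, then $v=\partial_\theta x$ solves $\dot v=DX_\theta\,v+iX_\theta$. Consequently $w=X_\theta\wedge v$ solves
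\begin{equation}\label{e.var}
\dot w=(\dv X_\theta)\,w+|X|^2 .
\end{equation}

\begin{lemma}\label{l.duff}
Each $x\in U$ lies on exactly one cycle, and this cycle belongs to $X_\theta$ for exactly one $\theta=\vartheta(x)\in\R/\pi\Z$. The set $U$ is open and $\vartheta$ is smooth on it. The cycle through $x$ is hyperbolic if and only if $\nabla\vartheta(x)\ne0$.

A point $x\in U$ remains in $U$ under small perturbations of $X$. Both $\nabla\vartheta(x)$ and the length $\ell(x)$ of the cycle through $x$ depend continuously on $X$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a cycle of $X_\theta$ and let $\theta'\not\equiv\theta\pmod\pi$. The field $X_{\theta'}$ is transverse to $\gamma$ and points to the same side of it everywhere. An orbit of $X_{\theta'}$ that crosses $\gamma$ can never cross back, so it is not a cycle. This proves the first statement.

Let $\Pi(s,\theta)$ be the return map on a transversal through $x\in U$. A solution of \eqref{e.var} with $w(0)=0$ is positive at all positive times, so $\partial_\theta\Pi\ne0$ at the point corresponding to $x$. We may therefore solve $\Pi(s,\theta)=s$ for $\theta$ by the implicit function theorem. The solution depends smoothly on $s$ and on parallel shifts of the transversal, and continuously, with its derivatives, on the field. This gives the openness, smoothness and continuity statements. Differentiating $\Pi(s,\vartheta)=s$ in $s$ gives $\partial_\theta\Pi\cdot\partial_s\vartheta=1-\partial_s\Pi$. Since $\vartheta$ is constant along the cycle, the criterion for hyperbolicity follows.
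\end{proof}

The values of $\theta$ for which $X_\theta$ has a non-hyperbolic cycle are the critical values of $\vartheta$. They form a null set by Sard's theorem. This is the first assertion of Theorem~\ref{t.rot}. The coarea formula for $\vartheta$ says that, for every family $\cA$ and every Borel function $f\ge0$,
\begin{equation}\label{e.coarea}
\int_0^\pi\sum_{\gamma\in\cA_\theta}\int_\gamma f\,ds\,d\theta=\int_{[\cA]}f\,|\nabla\vartheta|\,dx .
\end{equation}

Near a given cycle, lift $\vartheta$ to a real-valued function. Let $e=X_\vartheta/|X|$ be the unit tangent field of the cycles, and let $n=ie$. Put
$$h=n\cdot\nabla\vartheta,\qquad a=n\cdot\nabla\varphi .$$
Then $\nabla\vartheta=hn$ and $|a|\le|\nabla\varphi|$. A prime will denote differentiation with respect to arc length along a cycle. All our estimates come from the following identity.

\begin{lemma}\label{l.riccati}
Along every cycle, $h'=-h(a+h)$.
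\end{lemma}

\begin{proof}
The argument of $e$ is $\psi=\varphi+\vartheta$. Hence the Lie bracket of $e$ and $n$ is
$$[e,n]=-(e\cdot\nabla\psi)\,e-(n\cdot\nabla\psi)\,n .$$
Since $e\cdot\nabla\vartheta$ vanishes identically, we get
$$h'=[e,n]\cdot\nabla\vartheta=-(n\cdot\nabla\psi)\,h=-(a+h)h .\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{t.rot}, part (1)}
On a hyperbolic cycle $\gamma$ the function $h$ does not vanish, and $\nu=1/h$ satisfies $\nu'=a\nu+1$. Integrating by parts around $\gamma$,
$$\int_\gamma g\,ds=\int_\gamma g\,(\nu'-a\nu)\,ds=-\int_\gamma(g'+ag)\,\nu\,ds\le\int_\gamma\frac{|\nabla g|+g|\nabla\varphi|}{|\nabla\vartheta|}\,ds .$$
Sum over $\gamma\in\cA_\theta$, integrate in $\theta$, and apply \eqref{e.coarea}. \qed

\subsection{Proof of Theorem~\ref{t.rot}, part (2)}
Let $v=x-z$ and $\zeta=v\cdot\nabla\vartheta=h\,(v\cdot n)$. Along a cycle we have $n'=-(e\cdot\nabla\varphi)e$, so $(v\cdot n)'=-(e\cdot\nabla\varphi)(v\cdot e)$. By Lemma~\ref{l.riccati},
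$$\zeta'=-h\big(\zeta+a\,(v\cdot n)+(e\cdot\nabla\varphi)(v\cdot e)\big)=-h\,(\zeta+v\cdot\nabla\varphi).$$
On a hyperbolic cycle $h\neq0$, so $\zeta=-v\cdot\nabla\varphi$ at the maximum and at the minimum of $\zeta$. Therefore
\begin{equation}\label{e.max}
\max_\gamma|\zeta|\le\delta(r(\gamma))\qquad\text{for }\gamma\in\cA .
\end{equation}

The hyperbolic cycles that surround $z$ are covered by countably many smooth one-parameter families $\gamma_\theta$, in which $\gamma_\theta$ is a cycle of $X_\theta$. Since $\vartheta=\theta$ on $\gamma_\theta$, the normal velocity of such a family is $1/h$. The function $r=r(\gamma_\theta)$ is locally Lipschitz in $\theta$. Where it is differentiable, its derivative is the radial velocity at a point of $\gamma_\theta$ that realizes the extreme distance. At such a point $v$ is parallel to $n$. So for almost every $\theta$ with $\gamma_\theta\in\cA$, \eqref{e.max} gives
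$$\Big|\frac{dr}{d\theta}\Big|=\frac1{|h|}=\frac r{|\zeta|},\qquad\text{and hence}\qquad 1\le\frac{\delta(r)}r\Big|\frac{dr}{d\theta}\Big| .$$
Two distinct cycles that surround $z$ are disjoint, hence nested. Thus $\gamma\mapsto r(\gamma)$ is injective on $\cA$. Split $\cA$ into disjoint Borel pieces, each contained in one of the one-parameter families. Integrating the last inequality in $\theta$ over each piece and changing variables gives $\|\cA\|\le\int_{r_1}^{r_2}\delta(r)\,dr/r$. \qed

\subsection{Higher integrability}
The next estimate will provide uniform integrability in Section~\ref{s.lln}.

\begin{proposition}\label{p.lp}
For every family $\cA$ and every $1<p<\infty$,
$$\int_{[\cA]}|\nabla\vartheta|^p\,dx\le\int_{[\cA]}|\nabla\varphi|^p\,dx .$$
\end{proposition}

\begin{proof}
On a hyperbolic cycle, $|h|^{p-2}(a+h)=-|h|^{p-2}(\log|h|)'$ is the derivative of a function of $|h|$, so its integral vanishes. Since $h$ has constant sign, H\"older's inequality gives
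$$\int_\gamma|h|^{p-1}ds\le\int_\gamma|a||h|^{p-2}ds\le\Big(\int_\gamma\frac{|a|^p}{|h|}ds\Big)^{1/p}\Big(\int_\gamma|h|^{p-1}ds\Big)^{1-1/p}.$$
Hence $\int_\gamma|h|^{p-1}ds\le\int_\gamma|\nabla\varphi|^p|h|^{-1}ds$. Now apply \eqref{e.coarea}.
\end{proof}

\section{Counting local limit cycles}\label{s.local}

In the last two sections $X$ is drawn from the Kostlan ensemble and $d$ is large. Our aim here is to show that almost all limit cycles lie in a bounded region and have length comparable to $d^{-1/2}$.

\begin{proposition}\label{p.tight}
We have $\E\|\cC(X)\|\lesssim d$. Moreover, for every $\epsilon>0$ there is $A>1$ such that the following holds for all large $d$. The members of $\cC(X)$ that leave the disc $\{|x|\le A\}$, or whose length is outside $[A^{-1}d^{-1/2},Ad^{-1/2}]$, have expected mass at most $\epsilon d$.
\end{proposition}

\subsection{Local properties of the ensemble}
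Let $\jb x=(1+|x|^2)^{1/2}$. The polynomials $P$ and $Q$ have covariance $(1+x\cdot x')^d$. Hence
$$F(x):=\frac{X(x)}{\jb x^d}=G\Big(\frac{(1,x)}{\jb x}\Big),$$
where $G:S^2\to\R^2$ has independent Gaussian components with covariance $(\omega\cdot\omega')^d$. The map $x\mapsto(1,x)/\jb x$ multiplies angular lengths by $\jb x^{-1}$ and radial lengths by $\jb x^{-2}$. Its derivatives of order $k$ are $O_k(\jb x^{-k})$. Define
$$\lambda(x)=\jb x/\sqrt d,\qquad F_x(u)=F(x+\lambda(x)u).$$
Let $T_x$ be the linear map that multiplies the direction of $x$ by $1/\jb x$ and fixes the orthogonal direction; $T_0$ is the identity. We use the following standard facts, which are read off from the covariance.

\begin{itemize}
\item[(a)] The expected density of equilibria is $d/(2\pi\jb x^3)$. This is the Kac--Rice formula \cite{ek}.
\item[(b)] $F_x(0)$ is a standard Gaussian vector. It is independent of $DF_x(0)$, which is a standard Gaussian $2\times2$ matrix multiplied on the right by $T_x$.
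\item[(c)] The variable $M_x=1+\sup_{|u|\le1}(\|DF_x(u)\|+\|D^2F_x(u)\|)$ has moments of every order bounded uniformly in $x$ and $d$. Indeed, each derivative of $F_x$ has bounded variance on $|u|\le1$, and Sobolev's inequality applies.
\end{itemize}

By \eqref{e.angle} and (b), and since $1/|F_x(0)|$ has finite moments of all orders $p<2$,
\begin{equation}\label{e.moment}
\E|\nabla\varphi(x)|^p\lesssim_p\lambda(x)^{-p}\qquad\text{for }1\le p<2 .
\end{equation}
By H\"older's inequality, every event $E$ therefore satisfies
\begin{equation}\label{e.holder}
\E\big[|\nabla\varphi(x)|\,1_E\big]\lesssim\lambda(x)^{-1}\,\P(E)^{0.49}.
\end{equation}

For $R=1,2,4,\dots$ put $\lambda_R=R/\sqrt d$ and
$$\cC^R=\big\{\gamma\in\cC(X):\ R\le\min_{x\in\gamma}\jb x<2R\big\}.$$
These families partition $\cC(X)$.

\subsection{Long cycles}

\begin{lemma}\label{l.long}
For $0<\rho\le\sqrt d$ and every event $E$,
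$$\E\Big[1_E\,\big\|\{\gamma\in\cC^R:\ \ell(\gamma)\ge\rho\lambda_R\}\big\|\Big]\lesssim\frac d\rho\,\P(E)^{0.49}.$$
\end{lemma}

\begin{proof}
Such a cycle lies in $\{\jb x\ge R\}$. Its length inside $\{\jb x\le4R\}$ is at least $\min(\ell(\gamma),2R)\ge\rho\lambda_R$. Choose $0\le g\le1$ equal to $1$ on $\{\jb x\le4R\}$ and supported in $\{\jb x\le8R\}$, with $|\nabla g|\lesssim1/R$. By Theorem~\ref{t.rot}(1), the mass is
$$\lesssim\frac1{\rho\lambda_R}\int_{R\le\jb x\le8R}\Big(|\nabla\varphi|+\frac1R\Big)dx .$$
The lemma follows from \eqref{e.holder}, since $R^2/\lambda_R^2=d$.
\end{proof}

\subsection{Small cycles}

\begin{lemma}\label{l.small}
For $0<\rho\le\sqrt d/20$, the family $\cA=\{\gamma\in\cC^R:\ \rho\lambda_R\le\diam\gamma<2\rho\lambda_R\}$ satisfies
$$\E\|\cA\|\lesssim d\,\min\big(\rho^{-0.02}R^{-0.49},\ \rho^{0.17}R^{0.49}\big).$$
\end{lemma}

\begin{proof}
The members of $\cA$ lie in $\{R\le\jb x\le3R\}$ and have length at least $\rho\lambda_R$. Suppose that $\cA'\subset\cA$ is a family, and that for each $x$ the relation $x\in[\cA']$ implies an event of probability at most $\eta$. Then Theorem~\ref{t.rot}(1) with $g=1$ and \eqref{e.holder} give
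\begin{equation}\label{e.eta}
\E\|\cA'\|\lesssim d\rho^{-1}\eta^{0.49}.
\end{equation}
If $x\in\gamma\in\cA$, then $\gamma$ surrounds an equilibrium $z$, and $|x-z|\le2\rho\lambda_R\le R/10$. By (a), the probability that there is an equilibrium this close to $x$ is $O(\rho^2\lambda_R^2d/R^3)=O(\rho^2/R)$. Now \eqref{e.eta} gives the first bound.

For the second bound we may assume $\rho\le1/4$. Call an equilibrium $z$ \emph{regular} if $X(x)\ne0$ and $|(x-z)\cdot\nabla\varphi(x)|\le\rho^{1/2}$ whenever $0<|x-z|\le2\rho\lambda_R$.

If $\gamma\in\cA$ surrounds $z$, its largest distance from $z$ lies in $[\rho\lambda_R/2,2\rho\lambda_R]$. By Theorem~\ref{t.rot}(2), the members of $\cA$ that surround a given regular equilibrium have mass $O(\rho^{1/2})$. The expected total number of equilibria is $d$, by (a). So all cycles of this kind have expected mass $O(d\rho^{1/2})$.

Let $\cA'$ be the remaining family, and let $x\in[\cA']$. There is then an irregular equilibrium $z=x+\lambda(x)u$ with $|u|\le2\rho$. Apply Lemma~\ref{l.taylor} to $F_x$ on the disc of radius $2\rho$ about $u$. It shows that the least singular value of $DF_x(u)$ is less than $2M_x\rho^{1/2}$, since otherwise $z$ would be regular. Consequently
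$$|F_x(0)|\le2M_x\rho,\qquad|\det DF_x(0)|\lesssim M_x^2\rho^{1/2}.$$
By (c), $\P(M_x>\rho^{-1/40})\lesssim\rho^3$. The determinant of a standard Gaussian $2\times2$ matrix has a bounded density, and $\det T_x\ge1/(3R)$. So by (b) we may take
$$\eta\lesssim\rho^3+\rho^{2-1/20}\cdot R\rho^{1/2-1/20}\lesssim R\rho^{2.4}.$$
Then \eqref{e.eta} gives $\E\|\cA'\|\lesssim dR^{0.49}\rho^{0.176}$.
\end{proof}

\subsection{Large cycles}
Call $\gamma\in\cC^R$ \emph{large} if $\diam\gamma\ge R/10$.

\begin{lemma}\label{l.large}
The large cycles, over all $R$, have expected mass $O(\sqrt d\log d)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.long} with $\rho=\sqrt d/10$, each $R$ contributes $O(\sqrt d)$. It remains to treat $R>d^{C_0}$, where $C_0$ is a large constant.

Let $M=\sup_{S^2}\|DG\|$, and let $\mu$ be the minimum of $|G|$ on the equator, which corresponds to the line at infinity. Put $t=\sqrt R$, and let $E$ be the event that $M>t^{1/4}$ or $\mu\le2t^{-3/4}$. Sobolev's inequality gives $\E M^2\le d^{O(1)}$. If $M\le t^{1/4}$ and $\mu\le2t^{-3/4}$, then $|G|\le3t^{-3/4}$ at some point of a fixed $(1/t)$-net of the equator. Hence
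$$\P(E)\lesssim d^{O(1)}t^{-1/2}.$$

Suppose that $E$ fails, and let $|x|\ge t$. The point $(1,x)/\jb x$ is within distance $1/t$ of the equator, so $|F(x)|\ge\mu/2$. Also $|DF(x)x|\le M/|x|$. By \eqref{e.angle}, $|x\cdot\nabla\varphi(x)|\le t/|x|$. All equilibria then lie in $\{|x|<t\}$, whereas the members of $\cC^R$ lie in $\{|x|\ge R/2\}$. These cycles therefore surround the origin. Theorem~\ref{t.rot}(2), with the smallest distance and $\delta(r)=t/r$, gives $\|\cC^R\|\lesssim R^{-1/2}$.

On the event $E$ we use Lemma~\ref{l.long}. Altogether, the large members of $\cC^R$ have expected mass
$$\lesssim R^{-1/2}+\sqrt d\,\big(d^{O(1)}R^{-1/4}\big)^{0.49}.$$
The sum over dyadic $R>d^{C_0}$ is $O(1)$ if $C_0$ is large enough.
\end{proof}

\subsection{Proof of Proposition~\ref{p.tight}}
Sum Lemma~\ref{l.small} over $\rho=2^{-j}\sqrt d/20$, $j\ge0$. Use the first bound for $\rho\ge R^{-6}$ and the second for $\rho<R^{-6}$. This shows that the members of $\cC^R$ that are not large have expected mass $O(dR^{-1/3})$. Summing over $R$ and adding Lemma~\ref{l.large} gives $\E\|\cC(X)\|\lesssim d$.

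Given $\epsilon$, choose $R_0$ so that the large cycles and the cycles with $R>R_0$ together have expected mass at most $\epsilon d/2$ for large $d$. All other cycles lie in $\{|x|\le3R_0\}$. Among them, those of length greater than $Ad^{-1/2}$ have expected mass $O_{R_0}(d/A)$, by Lemma~\ref{l.long}. Those of length less than $A^{-1}d^{-1/2}$ have expected mass $O_{R_0}(dA^{-0.17})$, by Lemma~\ref{l.small}. It suffices to take $A$ large. \qed

\section{Proof of the law of large numbers}\label{s.lln}

We give the space of smooth vector fields the metrizable topology of locally uniform convergence of all derivatives. For a field $Y$, define
$$J(Y)=\frac{|\nabla\vartheta(0)|}{\ell(0)}\quad\text{if }0\in U(Y),\qquad J(Y)=0\quad\text{otherwise},$$
where $\vartheta$ and $\ell$ are those of Lemma~\ref{l.duff} for $Y$. Apply \eqref{e.coarea} with $f=1/\ell$, use \eqref{e.inv}, and rescale by $\lambda(x)$ at each point $x$. We obtain a formula of Kac--Rice type for limit cycles:
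\begin{equation}\label{e.kr}
\frac{\E N(X)}d=\frac1\pi\int_{\R^2}\E J(F_x)\,\frac{dx}{\jb x^2}.
\end{equation}

Let $\Xi_x$ be the stationary Gaussian field whose two components are independent and centered, with covariance $\exp(-|T_x(u-u')|^2/2)$. The covariance of $F_x$ converges to this one with all derivatives, so $F_x\to\Xi_x$ in law as $d\to\infty$. For $x\ne x'$, the cross-covariance of $F_x$ and $F_{x'}$ tends to zero exponentially fast, so the pair converges to a pair of independent fields. The constant of Theorem~\ref{t.kostlan} is
\begin{equation}\label{e.kappa}
\kappa=\frac1\pi\int_{\R^2}\E J(\Xi_x)\,\frac{dx}{\jb x^2}.
\end{equation}
Here $\frac1\pi\E J(\Xi_x)$ is the mean number of limit cycles of $\Xi_x$ per unit area.

For a continuous function $\chi:(0,\infty)\to[0,1]$ with compact support, put $J_\chi(Y)=\chi(\ell(0))J(Y)$, with the value $0$ if $0\notin U(Y)$.

\subsection{Continuity of the density}
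A \emph{saddle} is an equilibrium at which the derivative has negative determinant. A \emph{saddle connection} is a non-constant orbit that tends to a saddle in both time directions. The fields $Y_\theta$ all have the same saddles.

\begin{lemma}\label{l.saddle}
Assume that $\det DY\neq0$ at every equilibrium of $Y$. Then the saddle connections of all the fields $Y_\theta$ together cover a set of area zero.
\end{lemma}

\begin{proof}
For each $\theta$ there are countably many separatrices. So it suffices to show that only countably many $\theta$ admit a connection.

Let $x(t)$ be a connection of $Y_{\theta_0}$, and put $I(t)=\exp(-\int_0^t\dv Y_{\theta_0}(x(t'))\,dt')$. The two separatrices that coincide along it depend smoothly on $\theta$. Let $w^u$ and $w^s$ be the corresponding solutions of \eqref{e.var}. The product $Iw^u$ tends to zero as $t\to-\infty$, because $\partial_\theta x$ stays bounded and $I|Y|$ decays exponentially. Similarly $Iw^s\to0$ as $t\to+\infty$. Hence
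$$w^u(0)=\int_{-\infty}^0I|Y|^2\,dt>0,\qquad w^s(0)=-\int_0^\infty I|Y|^2\,dt<0 .$$
So the two separatrices move apart with nonzero speed as $\theta$ varies.

Fix compact local stable and unstable manifolds of the saddles, depending smoothly on $\theta$, and an integer $k$. Consider the $\theta$ for which a given local unstable manifold, flowed for time $k$, meets a given local stable manifold at a point other than the saddle. By the previous paragraph, each such $\theta$ is isolated among them. Every connection arises in this way for some $k$ and some pair of saddles, and the lemma follows.
\end{proof}

\begin{lemma}\label{l.cont}
For every $x$, the functional $J_\chi$ is almost surely continuous at $\Xi_x$.
\end{lemma}

\begin{proof}
By Bulinskaya's lemma \cite{aw}, the field $Y=\Xi_x$ almost surely satisfies the hypothesis of Lemma~\ref{l.saddle}. By that lemma, stationarity and Fubini's theorem, almost surely the origin is not an equilibrium and does not lie on a saddle connection of any $Y_\theta$. Fix such a $Y$, and let $Y^k\to Y$.

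If $0\in U(Y)$, then $J_\chi(Y^k)\to J_\chi(Y)$ by Lemma~\ref{l.duff}. Suppose that $0\notin U(Y)$, and let $\chi$ be supported in $[1/A,A]$. We show that $J_\chi(Y^k)=0$ for large $k$. Otherwise, along a subsequence, the origin lies on a cycle $\gamma_k$ of $(Y^k)_{\theta_k}$, with $\ell(\gamma_k)\to\ell\in[1/A,A]$ and $\theta_k\to\theta$.

Parametrize orbits by arc length, starting at the origin. The curves $\gamma_k$ converge to the orbit of $Y_\theta$ on every compact parameter interval on which the latter is defined. If the forward orbit of $Y_\theta$ had length greater than $\ell$, it would return to the origin, contradicting $0\notin U(Y)$. So it has finite length, and it tends to an equilibrium $z$.

We claim that $z$ is a saddle. If not, the eigenvalues of $DY_\theta(z)$ have positive product, and there are three cases.
\begin{itemize}
\item Their real parts are positive. Then no other orbit tends to $z$.
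\item They are purely imaginary. Let $r$ be the distance to $z$ in a norm preserved by the linearized flow. Near $z$ we have $|\dot r|\lesssim r^2$, while the speed is $\gtrsim r$. So $\log r$ has bounded derivative with respect to arc length, and $z$ cannot be reached within finite length.
\item Their real parts are negative. Then a small neighborhood of $z$, not containing the origin, is forward invariant for $(Y^k)_{\theta_k}$ when $k$ is large. The cycle $\gamma_k$ enters it and cannot return to the origin.
\end{itemize}
Each case is impossible, so $z$ is a saddle. The same argument applies to the backward orbit. Thus the origin lies on a saddle connection of $Y_\theta$, a contradiction.
\end{proof}

\subsection{Convergence of the mean}
For $A>1$, let $D=\{|x|\le A\}$. Choose $\chi=\chi_A$ equal to $1$ on $[1/(2A^2),A]$ and increasing with $A$. Put
$$\kappa_{A,d}=\frac1\pi\int_D\E J_\chi(F_x)\frac{dx}{\jb x^2},\qquad\kappa_A=\frac1\pi\int_D\E J_\chi(\Xi_x)\frac{dx}{\jb x^2}.$$

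Let $\cA$ be the family of members of $\cC(X)$ that meet $D$ and have length at most $C_Ad^{-1/2}$, for a suitably large $C_A$. For large $d$ they lie in $\{|x|\le2A\}$. By Proposition~\ref{p.lp} and \eqref{e.moment},
$$\int_D\E J_\chi(F_x)^{3/2}dx\lesssim_Ad^{-3/4}\,\E\int_{[\cA]}|\nabla\vartheta|^{3/2}dx\le d^{-3/4}\int_{|x|\le2A}\E|\nabla\varphi|^{3/2}dx\lesssim_A1 .$$
So, with $x$ uniform in $D$, the variables $J_\chi(F_x)$ are uniformly integrable. By Lemma~\ref{l.cont} they converge in law to $J_\chi(\Xi_x)$. Hence $\kappa_{A,d}\to\kappa_A$ as $d\to\infty$.

Compare $\kappa_{A,d}$ with \eqref{e.kr}. By \eqref{e.coarea}, a cycle that lies in $D$ and has length in $[A^{-1}d^{-1/2},Ad^{-1/2}]$ makes the same contribution to both. Proposition~\ref{p.tight} therefore gives
$$0\le\frac{\E N(X)}d-\kappa_{A,d}\le\epsilon$$
when $A$ is large in terms of $\epsilon$ and $d$ is large. It also gives $\kappa_A\lesssim1$. By monotone convergence $\kappa_A\uparrow\kappa$, so $\kappa<\infty$ and
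\begin{equation}\label{e.mean}
\E N(X)/d\to\kappa .
\end{equation}

\subsection{Concentration and positivity}
Fix a continuous, compactly supported function $\psi\ge0$ on $\R^2$ with $\int\psi=1$. Define
$$\Phi(Y)=\sum_\gamma\frac{\chi(\ell(\gamma))}{\ell(\gamma)}\int_\gamma\psi\,ds ,$$
where the sum runs over the hyperbolic cycles of $Y$ itself. Hyperbolic cycles persist under perturbation, so $\Phi$ is lower semicontinuous. The law of $\Xi_x$ is invariant under translations and under $Y\mapsto Y_\theta$. Hence \eqref{e.coarea} gives
\begin{equation}\label{e.Phi}
\E\Phi(\Xi_x)=\tfrac1\pi\,\E J_\chi(\Xi_x).
\end{equation}

The Cameron--Martin space of each component of $\Xi_x$ contains $e^{-|T_xu|^2/2}$ times every polynomial. So the law of $\Xi_x$ has full support. The set $\{\Phi>0\}$ is open and nonempty, and therefore \eqref{e.Phi} is positive for every $x$. This proves $\kappa>0$.

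Uniformly in $y\in\R^2$, we have
$$\int_D\psi\Big(\frac{y-x}{\lambda(x)}\Big)\frac{dx}{\lambda(x)^2}\le1+o(1),$$
because $\lambda(x)/\lambda(y)\to1$ on the support of the integrand. Average this over the points $y$ of a hyperbolic cycle of $X$, and sum over the cycles. We get
\begin{equation}\label{e.sandwich}
(1+o(1))\frac{N(X)}d\ge\int_D\Phi(F_x)\frac{dx}{\jb x^2}.
\end{equation}

A nonnegative lower semicontinuous function on a metric space is an increasing limit of bounded continuous nonnegative functions. So, given $\epsilon>0$, by \eqref{e.Phi} we may choose $A$ and a bounded continuous function $0\le\Phi_0\le\Phi$ such that
$$\int_D\E\Phi_0(\Xi_x)\frac{dx}{\jb x^2}\ge\kappa-\epsilon .$$
For $x\neq x'$, the covariance of $\Phi_0(F_x)$ and $\Phi_0(F_{x'})$ tends to zero. By bounded convergence, $\int_D\Phi_0(F_x)\jb x^{-2}dx$ converges in $L^2$ to the left side of the last display. With \eqref{e.sandwich}, this shows that
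$$\P\big(N(X)/d<\kappa-2\epsilon\big)\to0 .$$
Since $\epsilon$ is arbitrary, $\E(\kappa-N(X)/d)_+\to0$. Finally, by \eqref{e.mean},
$$\E\Big|\frac{N(X)}d-\kappa\Big|=\Big(\frac{\E N(X)}d-\kappa\Big)+2\,\E\Big(\kappa-\frac{N(X)}d\Big)_+\longrightarrow0 .$$
This completes the proof of Theorem~\ref{t.kostlan}. \qed

\end{document}
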